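\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\disc}{disc}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Four Moment theorem at stretched exponential scales]{Universality at stretched exponential scales in random matrices with external source}
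\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W_n=\frac1{\sqrt n}M_n+D_n$, where $M_n$ is a Wigner matrix and $D_n$ is any bounded real diagonal matrix. The Four Moment theorem of O'Rourke and Vu compares bulk eigenvalues of two such matrices at a scale $n^{-1-c}$, just below the mean spacing. We prove that the comparison holds down to the scale $\exp(-n^c)$. The entries need no density and may be discrete.

The proof rests on a pointwise local limit theorem for the eigenvalues. With no moment matching, it also shows that the sine process gives the correct asymptotics for the probability of finding eigenvalues in prescribed intervals of length $\exp(-n^c)$. This applies, for instance, to symmetric Bernoulli matrices.
\end{abstract}

\maketitle

\section{Introduction}

How closely can one look at the eigenvalues of a random matrix before the law of its entries becomes visible? We first recall what is known when there is no source.

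\subsection{Wigner random matrices}

\begin{definition}
A \emph{Wigner matrix} is a Hermitian matrix $M_n=(\zeta_{ij})_{i,j=1}^n$ whose entries on and above the diagonal are independent and centered, with variance $1$ off the diagonal and a fixed variance $\sigma^2>0$ on it.
\end{definition}

Write $\lambda_1(A)\le\dots\le\lambda_n(A)$ for the eigenvalues of a Hermitian matrix $A$. In the bulk, the eigenvalues of $\frac1{\sqrt n}M_n$ are about $1/n$ apart. The Four Moment theorem of Tao and Vu \cite{TVuniv} says that four moments of the entries determine the joint law of finitely many of them, down to a scale $n^{-1-c}$.

Smooth entries allow one to go much further. Maltsev and Schlein \cite{MS} found the mean density of states on arbitrarily short intervals. Tao and Vu \cite{TVmeh} proved local $L^1$ convergence of the correlation functions, and Bourgade \cite{Bo} proved universality of the smallest gaps.

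For discrete entries, the comparison method meets an obstacle at the scale $n^{-3/2}$. This is the distance by which an eigenvalue moves when one entry is changed, so at finer scales a test function cannot be expanded in that entry. Landon, Lopatto and Marcinek \cite{LLM} compare extremal statistics at the scale $n^{-1-c}$. Zhang \cite{Z} reaches $n^{-3/2+\eps}$ by matching many moments, for entries supported on sufficiently many points.

At far smaller scales, Littlewood--Offord theory provides upper bounds on the probability of finding an eigenvalue in a short interval. See Vershynin \cite{Ve}, Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS}, and, for several intervals, Han \cite{H}. The bound in \cite{CJMS} is sharp up to a constant factor. For matrices with iid entries and no symmetry, Sah, Sahasrabudhe and Sawhney \cite{SSS} obtained the exact asymptotics of the least singular value at exponentially small scales.

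\subsection{Random matrices with external source}

The model of this paper is
$$ W_n:=\frac1{\sqrt n}M_n+D_n,\qquad D_n=\operatorname{diag}(d_1,\dots,d_n), $$
with deterministic real $d_a$. Its spectrum is approximated by the probability density $\rho_n$ whose Stieltjes transform $m$ solves Pastur's equation \cite{P}
\begin{equation}\label{eq:pastur}
m(z)=g(z+m(z)),\qquad g(w):=\frac1n\sum_{a=1}^n\frac1{d_a-w},\qquad \Im z>0.
\end{equation}
This density is continuous and supported in $[-\|D_n\|-2,\|D_n\|+2]$; see Biane \cite{B}. Bleher and Kuijlaars \cite{BK} and Shcherbina \cite{S} found the sine kernel in the bulk when $M_n$ is drawn from the GUE. For general entries one has the following comparison.

\begin{theorem}[O'Rourke--Vu, \cite{OV}]\label{thm:OV}
There is $c_0>0$ with the following property. Let $M_n,M_n'$ be Wigner matrices with sub-exponential tails whose moments agree up to order $4$ off the diagonal and up to order $2$ on it. Suppose that the $d_a$ take values in a fixed finite set, with frequencies converging to positive limits at rate $O(1/n)$, and that the limiting density is positive in the interior of its support. For fixed $k$, bulk indices $i_1<\dots<i_k$, large $n$, and $G:\R^k\to\R$ with $|\nabla^jG|\le n^{c_0}$ for $0\le j\le5$, the expectation of $G(n\lambda_{i_1},\dots,n\lambda_{i_k})$ changes by at most $n^{-c_0}$ when $M_n$ is replaced by $M_n'$.
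\end{theorem}

Universality of the correlation functions is now known for general sources and without moment matching. See Lee, Schnelli, Stetler and Yau \cite{LSSY}, Landon, Sosoe and Yau \cite{LSY}, and Erd\H os, Kr\"uger and Schr\"oder \cite{EKS}. These results also concern test functions on the scale of the mean spacing.

Our goal is to replace the derivative bound $n^{c_0}$ in Theorem \ref{thm:OV} by $\exp(n^c)$. To our knowledge this is new even for $D_n=0$ and $k=1$.

\section{Main Results}\label{sec:results}

Let $\F$ be $\R$ or $\C$, and fix a constant $C_0\ge2$.

\begin{definition}[Condition {\bf C0}]
A Wigner matrix with entries in $\F$ satisfies condition {\bf C0} if
$$ \P(|\zeta_{ij}|\ge t^{C_0})\le e^{-t}\qquad\text{for all } t\ge C_0 \text{ and all } i,j, $$
and, when $\F=\C$, if also $|\E\zeta_{ij}^2|\le1-1/C_0$ for $i\ne j$.
\end{definition}

The tail bound is that of \cite{OV}. The last requirement, which is not made there, keeps complex entries from concentrating on a line. The entries need not be identically distributed. The only assumption on the source, in force throughout the paper, is
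$$ \|D_n\|\le C_0. $$

\begin{definition}[Bulk]
For $\eps>0$, put $\B_\eps:=\{x:\rho_n(x)\ge\eps\}$. We call $i$ an \emph{$\eps$-bulk index} if $i/n=\int_{-\infty}^x\rho_n$ for some $x\in\B_\eps$.
\end{definition}

In the setting of Theorem \ref{thm:OV}, the densities $\rho_n$ converge uniformly, because they are equicontinuous (Lemma \ref{lem:stab}). The bulk indices of that theorem are therefore bulk indices in our sense. Two random variables \emph{match to order $j$} if the mixed moments of their real and imaginary parts agree up to total degree $j$.

\begin{theorem}[Four Moment theorem for rough test functions]\label{thm:main}
For every $k\ge1$ and $\eps>0$ there is $c=c(k,\eps,C_0)>0$ such that the following holds for large $n$. Let $M_n,M_n'$ satisfy condition {\bf C0}, with entries matching to order $4$ off the diagonal and to order $2$ on it. Put $W_n'=\frac1{\sqrt n}M_n'+D_n$. Let $G:\R^k\to[-1,1]$ have Lipschitz constant at most
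$$ \exp(n^c). $$
Then, for all $\eps$-bulk indices $i_1<\dots<i_k$,
$$ \big|\E G(\lambda_{i_1}(W_n),\dots,\lambda_{i_k}(W_n))-\E G(\lambda_{i_1}(W_n'),\dots,\lambda_{i_k}(W_n'))\big|\le n^{-c}. $$
\end{theorem}

Kantorovich duality for the metric $\min(1,\exp(n^c)\|x-y\|)$ turns this into a coupling.

\begin{corollary}
Under the same assumptions, $W_n$ and $W_n'$ can be coupled so that, with probability at least $1-n^{-c}$,
$$ |\lambda_{i_l}(W_n)-\lambda_{i_l}(W_n')|\le\exp(-n^c),\qquad l=1,\dots,k. $$
\end{corollary}

The next result needs no moment matching. Let $\Upsilon_k$ be the $k$-point function of the bulk limit of the GOE (if $\F=\R$) or the GUE (if $\F=\C$), normalized so that $\Upsilon_1=1$. In the complex case,
$$ \Upsilon_k(u)=\det\Big(\frac{\sin\pi(u_i-u_j)}{\pi(u_i-u_j)}\Big)_{i,j=1}^k. $$

\begin{theorem}[The sine process on very short intervals]\label{thm:sine}
Let $M_n$ satisfy condition {\bf C0}, let $x_n\in\B_\eps$, and fix distinct $u_1,\dots,u_k\in\R$. Put $z_l=x_n+u_l/(n\rho_n(x_n))$. There is $c>0$ such that, whenever $\exp(-n^c)\le\delta=o(1/n)$,
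\begin{multline*}
\P\big(W_n\text{ has an eigenvalue in }[z_l-\delta,z_l+\delta]\text{ for each }l\big)\\
=(\Upsilon_k(u)+o(1))\,\big(2n\rho_n(x_n)\delta\big)^k.
\end{multline*}
\end{theorem}

For example, the least singular value of a symmetric matrix of random signs is at most $t/\sqrt n$ with probability $(2/\pi+o(1))t$, for $\exp(-n^c)\le t=o(1)$.

\begin{remark}
In both theorems the scale has the right form $\exp(-n^{\Theta(1)})$. A symmetric sign matrix has two equal rows with probability at least $2^{-n}$, so Theorem \ref{thm:sine} fails for $\delta=3^{-n}$. The GOE can be matched to order $4$ by entries taking three values. Then $\lambda_i$ takes at most $3^{n^2}$ values, while for the GOE it has density $O(n)$. So Theorem \ref{thm:main} fails for the Lipschitz constant $4^{n^2}$. We do not determine the optimal exponents. Our $c$ is small and, unlike $c_0$ in Theorem \ref{thm:OV}, depends on $k$.
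\end{remark}

\subsection{A local limit theorem}

Both theorems come from a statement about a single ensemble: the law of the eigenvalues has no structure between the scales $\exp(-n^c)$ and $n^{-1-\alpha}$. For $I=(i_1,\dots,i_k)$ and $z\in\R^k$, define
\begin{align*}
p^I_\delta(z)&:=(2\delta)^{-k}\,\P\big(|\lambda_{i_l}(W_n)-z_l|\le\delta\text{ for all }l\big),\\
q_\delta(z)&:=(2\delta)^{-k}\,\P\big(\min_i|\lambda_i(W_n)-z_l|\le\delta\text{ for all }l\big).
\end{align*}

\begin{theorem}[Local limit theorem]\label{thm:llt}
For $k\ge1$, $\eps>0$ and $0<\alpha<1$ there is $c=c(k,\eps,\alpha,C_0)>0$ such that the following holds for large $n$. Let $M_n$ satisfy condition {\bf C0}, and let $z_1,\dots,z_k\in\B_\eps$ be at distance at least $n^{-1-c}$ from each other. If $\exp(-n^c)\le\delta\le\delta_0:=n^{-1-\alpha}$, then for every $I$,
\begin{equation}\label{eq:llt}
|p^I_\delta(z)-p^I_{\delta_0}(z)|\le n^{-c}\big(p^I_{\delta_0}(z)+p^I_{1/n}(z)\big)+\exp(-n^c).
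\end{equation}
Moreover,
\begin{equation}\label{eq:llt2}
q_\delta(z)\ge(1-n^{-c})q_{\delta_0}(z)-n^{k-c}.
\end{equation}
\end{theorem}

\subsection{Overview}

Sections \ref{sec:tools} and \ref{sec:esd} contain general tools and a local law with stretched exponential error probability. The arguments there are standard.

The main step is in Section \ref{sec:fourier}. Let $A$ be a minor of $W_n$, and let $x,y$ be two of the deleted columns. We show that the joint Fourier transform of the forms $x^*(A-z_l)^{-1}y$ is very small up to frequency $\exp(n^c)$. Resampling some rows of $A$ changes each form by a sum of products of two forms of the same kind. If the factors are equidistributed at scale $1/\Theta$, their products oscillate at frequencies up to nearly $\Theta^2$. About $\log n$ iterations of this observation reach the required frequency. No inverse Littlewood--Offord theorem is used. The argument is related in spirit to the decoupling of Costello, Tao and Vu \cite{CTV}, and to Bourgain's Fourier decay for multiplicative convolutions \cite{Bg}.

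Section \ref{sec:llt} transfers this smoothness to the eigenvalues and proves Theorem \ref{thm:llt}. The plan of reducing a very fine scale to a coarse one, where universality is available, also appears in \cite{SSS}. Theorems \ref{thm:main} and \ref{thm:sine} are proved in Section \ref{sec:4moment}.

\section{General tools and notation}\label{sec:tools}

\subsection{Notation}

Throughout, $n$ is large and $W=W_n$. We write $X\ll Y$ or $X=O(Y)$ for $|X|\le CY$. The constant may depend on $C_0,k,\eps$ and on fixed exponents, except that the exponent in $L^{O(1)}$ is absolute. A quantity is \emph{negligible} if it is $O(\exp(-n^{c}))$ for some constant $c>0$. An event is \emph{typical} if its complement has negligible probability. We use $\ii$ for the imaginary unit, $\|\cdot\|$ for the Euclidean and operator norms, and $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm. We put $\beta=\dim_\R\F$, and $|\theta|=\max_l|\theta_l|$ for $\theta\in\F^k$.

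A random vector $x\in\F^s$, $s\le n$, is \emph{admissible} if the coordinates of $\sqrt n\,x$ are independent and satisfy the conditions that {\bf C0} places on off-diagonal entries.

\subsection{Tools}

The following bound is standard; see \cite[Appendix B]{EYY}. It follows from Markov's inequality, since the Marcinkiewicz--Zygmund inequality and decoupling bound the normalized $L^p$ norms by a fixed power of $p$. It covers bilinear forms in two independent vectors as a special case.

\begin{lemma}[Large deviations]\label{lem:ld}
There is $c_1=c_1(C_0)>0$ such that, if $\xi$ has independent centered coordinates with unit variance and the tail bound of {\bf C0}, then for every vector $b$, matrix $B$ and $t\ge1$,
$$ \P(|b^*\xi|>t\|b\|)+\P(|\xi^*B\xi-\tr B|>t\|B\|_\HS)\ll\exp(-t^{c_1}). $$
\end{lemma}

For a random vector $\xi\in\R^d$ with independent copy $\xi'$, and $U\in(0,\infty)^d$, put
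$$ \pi(\xi,U):=\P(|\xi_j-\xi_j'|\le1/U_j\text{ for all }j). $$
The first part of the next lemma is a form of Esseen's inequality. The second is the double large sieve of Bombieri and Iwaniec \cite{BI}.

\begin{lemma}\label{lem:sieve}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}[(a)]
\item If $\vartheta$ is uniform on $\prod_j[-U_j,U_j]$, then $\pi(\xi,U)\le C^d\,\E_\vartheta|\E_\xi e^{\ii\vartheta\cdot\xi}|^2$.
\item Let $\xi,\eta\in\R^d$ be independent. Let $|f|,|h|\le1$ be supported in $\prod_j[-U_j,U_j]$ and $\prod_j[-V_j,V_j]$ respectively. Then
$$ |\E f(\xi)h(\eta)e^{\ii\xi\cdot\eta}|^2\le C^d\,\pi(\xi,V)\,\pi(\eta,U)\prod_j(1+U_jV_j). $$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The product of triangular densities on the box is at most $2^d$ times the uniform density. Its Fourier transform is nonnegative, and is at least $C^{-d}$ on $\prod_j[-1/U_j,1/U_j]$. Evaluate this transform at $\xi-\xi'$ and take expectations.

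(b) Let $\mu,\nu$ be the laws of $\xi,\eta$ weighted by $f,h$. Let $\phi_V$ be the uniform density on the centered box with sides $1/V_j$. Then $\nu':=\nu/\hat\phi_V$ satisfies $|\nu'|\le C^d|\nu|$, and the expectation equals $\int(\mu*\phi_V)\,\widehat{\nu'}$. The first factor is supported in the box with half-sides $U_j':=U_j+1/V_j$, and $\|\mu*\phi_V\|_2^2\le\pi(\xi,V)\prod_jV_j$. By Plancherel's theorem, the integral of $|\widehat{\nu'}|^2$ over that box is at most
$$ C^d\|\nu'*\phi_{U'}\|_2^2\le C^{3d}\pi(\eta,U)\prod_jU_j'. $$
Apply the Cauchy--Schwarz inequality and enlarge $C$.
\end{proof}

\subsection{Discrepancy}

Given the laws of two independent admissible vectors $x,y\in\F^s$, and an $s\times s$ matrix $F$ over $\F$, define
$$ \disc F=\disc_{x,y}F:=\sup_{f,h}\big|\E f(x)h(y)\exp(\ii\Re x^*Fy)\big|. $$
The supremum is over measurable $f,h$ of modulus at most $1$ that vanish outside the ball of radius $2$. If $F$ is random, it is held fixed in this expectation.

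\begin{lemma}\label{lem:disc}
\begin{enumerate}[(a)]
\item If $F_0$ is a principal submatrix of $F$, then $\disc F\le\disc F_0$, where $x,y$ are restricted to the corresponding coordinates.
\item $\disc(F+H)\le(2+\|H\|)^{O(\rank H)}\disc F$.
\item If $F$ is random, $\Gamma$ is an event, and $(F',\Gamma')$ is an independent copy of the pair, then $(\E\one_\Gamma\disc F)^2\le\E\one_\Gamma\one_{\Gamma'}\disc(F-F')$.
\item For every $v\in\F^s$,
$$ \E_y\big|\E_x\exp(\ii\Re x^*(Fy+v))\big|\le\disc F+\P(\|x\|>2)+\P(\|y\|>2). $$
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), condition on the other coordinates and absorb the resulting phases into $f$ and $h$.

For (b), the singular value decomposition writes $\Re x^*Hy$ as a sum of at most $2\rank H$ terms $t\,\xi(x)\eta(y)$, with $|t|\le\|H\|$ and $|\xi|,|\eta|\le2$ on the ball. After a smooth cutoff in $(\xi,\eta)$, the function $e^{\ii t\xi\eta}$ has a Fourier transform of $L^1$ norm $O((1+|t|)^4)$. Fourier inversion now separates the variables.

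For (c), choose nearly optimal $f_F,h_F$ from a countable dense family, and adjust their phase so that the expectation is nonnegative. Apply the Cauchy--Schwarz inequality in $(x,y)$ to $\E_F\one_\Gamma f_F(x)h_F(y)\exp(\ii\Re x^*Fy)$, and expand the square.

For (d), restrict $x,y$ to the ball. Absorb $\exp(\ii\Re x^*v)$ into $f$, and the phase of the inner expectation into $h$.
\end{proof}

\section{Asymptotics for the spectrum and delocalization}\label{sec:esd}

\begin{lemma}[Stability]\label{lem:stab}
On the upper half-plane, $|m|\le1$ and $|1-g'(z+m)|\ge2(\Im m)^2$. The function $\rho_n^3$ is Lipschitz with an absolute constant. Also $\Im m(x+\ii\eta)\gg1$ for $x\in\B_\eps$ and $0<\eta\le10$.
\end{lemma}

\begin{proof}
Put $g_a=(d_a-z-m)^{-1}$. The imaginary part of \eqref{eq:pastur} gives $\frac1n\sum|g_a|^2\le1$. Hence $|m|\le1$, $|g'(z+m)|\le1$, and
$$ \Re(1-g'(z+m))=1-\frac1n\sum_a|g_a|^2+\frac2n\sum_a(\Im g_a)^2\ge2(\Im m)^2. $$
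Since $m'=g'/(1-g')$, the function $(\Im m)^3$ is Lipschitz. In particular $\rho_n\ge\eps/2$ on a neighborhood of fixed size around each $x\in\B_\eps$. The last claim follows from the Poisson integral formula.
\end{proof}

\begin{lemma}[Local law]\label{lem:local}
Fix $0<\gamma<1$. Let $A$ be a principal submatrix of $W$ of size at least $n-\sqrt n$, and put $m_A(z)=\frac1n\tr(A-z)^{-1}$. Typically, for all $z=x+\ii\eta$ with $x\in\B_\eps$ and $n^{\gamma-1}\le\eta\le10$, we have $m_A(z)=m(z)+o(1)$, and all entries of $(A-z)^{-1}$ are $O(1)$. Moreover, if $i$ is an $\eps$-bulk index, then typically $\lambda_i(W)$ and $\lambda_{i+1}(W)$ lie within $o(1)$ of $\B_\eps$.
\end{lemma}

\begin{proof}
Let $T$ be a set of one or two indices. We combine Schur's formula, Lemma \ref{lem:ld}, the identity $\|(A-z)^{-1}\|_\HS^2=n\Im m_A/\eta$ for the minors of $A$, and interlacing. They show that the $T\times T$ block of $(A-z)^{-1}$ typically equals
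$$ \big((D_n)_{TT}-z-m_A+E_T\big)^{-1},\qquad \|E_T\|\le n^{-\gamma/3}(1+|m_A|). $$
A net of polynomial size makes this simultaneous in $T$, in $|x|\le C_0+2$ and in $n^{\gamma-1}\le\eta\le10$. Wherever $m_A=O(1)$ and $\Im(z+m_A)\gg1$, the entries are therefore $O(1)$, and
$$ m_A=g(z+m_A)+O(n^{-\gamma/3}). $$
At $\eta=10$ the map $g(z+\cdot)$ is a contraction, so $m_A=m+o(1)$. Now let $x\in\B_\eps$, and suppose that $|m_A-m|$ is below a small constant. Lemma \ref{lem:stab} and Taylor's formula give $|m_A-m|\ll|m_A-m|^2+n^{-\gamma/3}$, and so $|m_A-m|\ll n^{-\gamma/3}$. By continuity this bound persists as $\eta$ decreases.

The densities $\rho_n$ are uniformly bounded and have uniformly bounded support. By compactness, the estimate at $\eta=10$ implies that the empirical distribution function of $W$ is uniformly within $o(1)$ of that of $\rho_n$. This gives the last claim.
\end{proof}

Let $A$ have eigenvalues $\mu_j$ and orthonormal eigenvectors $v_j$. For $L=n^\gamma$, call $A$ \emph{$L$-regular} if, for every $x\in\B_{\eps/2}$, some $\mu_j$ lies within $L/n$ of $x$, and
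\begin{equation}\label{eq:regular}
\sum_{|\mu_j-x|\le t/n}|v_j(a)|^2\le Ct/n\qquad\text{for all $a$ and all }t\ge L.
\end{equation}
For a suitable $C$, the matrices of Lemma \ref{lem:local} are typically $L$-regular. Indeed, \eqref{eq:regular} follows from the bound on the diagonal of the resolvent. If no eigenvalue were within $L/n$ of $x$, then \eqref{eq:regular} would give $\Im m_A(x+\ii\sqrt L/n)=o(1)$, contrary to the two lemmas.

For real $z$ and $t\ge1$, define the truncated resolvents
$$ R^t_A(z):=\sum_{|\mu_j-z|>t/n}\frac{v_jv_j^*}{\mu_j-z},\qquad R_A(z):=R_A^1(z). $$
Let $A$ be $L$-regular, $z\in\B_\eps$ and $t\ge L$. Dyadic summation of \eqref{eq:regular} gives, for $R=R_A(z)$ and $R^t=R_A^t(z)$,
\begin{equation}\label{eq:R}
\begin{gathered}
\|R\|\le n,\qquad |R_{ab}|\ll L,\qquad \|Re_a\|^2\ll nL,\qquad \|R^t\|_\HS^2\ll n^2/t,\\
\rank\big((A-z)R-1\big)\ll L,\qquad \#\{j:|\mu_j-z|\le t/n\}\ll t.
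\end{gathered}
\end{equation}

We also need a weak bound on the gaps. Its proof follows Nguyen, Tao and Vu \cite{NTV}.

\begin{lemma}[Eigenvalue gap]\label{lem:gap}
Let $0<c<1/4$, and let $i$ be an $\eps$-bulk index. Then $\P(\lambda_{i+1}(W)-\lambda_i(W)\le3n^{-1-c})\ll n^{-c/2}$.
\end{lemma}

\begin{proof}
Put $\Delta=3n^{-1-c}$ and $L=n^{c/4}$. Let $u$ be the $i$th unit eigenvector of $W$. Delete row and column $a$; let $w_a$ be the $i$th unit eigenvector of the minor, and $x_a$ the deleted column without its diagonal entry. If the gap is at most $\Delta$, the eigenvector equation and interlacing give $|u(a)|\,|w_a^*x_a|\le\Delta$. So the indices $a$ with $\sqrt n|w_a^*x_a|\le2n\Delta$ carry at least $3/4$ of the mass of $u$. Typically $|u(a)|^2\ll L/n$, and then there are $\gg n/L$ such indices. By \eqref{eq:regular} for the minor and the Berry--Esseen theorem, a given $a$ is such an index with probability $O(n\Delta+\sqrt{L/n})$. Markov's inequality completes the proof.
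\end{proof}

\section{Fourier decay for the resolvent}\label{sec:fourier}

Given $z_1,\dots,z_k\in\B_\eps$ and $\theta\in\F^k$, put
$$ F_\theta(A):=\sum_{l=1}^k\theta_lR_A(z_l). $$

\begin{proposition}\label{prop:fourier}
For $0<\kappa\le1/(200k)$ there is $c_2>0$ with the following property. Let $A$ be a principal submatrix of $W$ of size $N\ge n-n^{1/4}$. Suppose that the $z_l$ are at distance at least $n^{-1-c_2}$ from each other. Then there is a typical event $\mathcal E$, determined by $A$, such that
$$ \E\big[\one_{\mathcal E}\disc_{x,y}F_\theta(A)\big]\le\exp(-n^{c_2}) $$
for all admissible $x,y$ and all $\theta$ with $n^\kappa\le|\theta|\le\exp(n^{c_2})$.
\end{proposition}

In this section we use the parameters
$$ K=n^\kappa,\qquad J=\lfloor K^{1/(8k)}\rfloor,\qquad h_0=n^\omega,\qquad L=n^{\omega/4}. $$
Lemma \ref{lem:ld} will be applied polynomially many times, always with $t\gg\sqrt J$. We choose $\omega>0$ so small that $h_0L\le\sqrt J$ and that the resulting exceptional probabilities are at most $e^{-3h_0}$. We take $c_2\le\omega/4$, so that $n|z_l-z_{l'}|\ge1/L$ for $l\ne l'$.

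\subsection{Low frequencies}

\begin{lemma}\label{lem:base}
If $A$ is $L$-regular and $K\le|\theta|\le n^{1/4}$, then $\disc F_\theta(A)\le e^{-h_0}$.
\end{lemma}

\begin{proof}
We first show that the normal matrix $F=F_\theta(A)$ has $J$ eigenvalues of modulus at least $n$. Assume $|\theta_1|=|\theta|$, put $t_l=n(z_l-z_1)$, and write
$$ \sum_l\frac{\theta_l}{t-t_l}=\frac{P(t)}{\prod_l(t-t_l)},\qquad \deg P<k,\qquad |P(0)|=|\theta|\prod_{l\ge2}|t_l|. $$
By regularity, we can select $J+k$ of the numbers $n(\mu_j-z_1)$ that lie in $[L,O(JL)]$, are $L$-separated, and are at distance more than $1$ from every $t_l$. By Lagrange interpolation at $0$, any $k$ of them include a point with $|P(t)|\gg|P(0)|J^{-k}$. So at least $J$ of them have this property. At each selected point, $\prod_l|t-t_l|\ll(JL^2)^k\prod_{l\ge2}|t_l|$. The corresponding eigenvalues of $F/n$ thus have modulus $\gg KJ^{-4k}\ge\sqrt K$, as required.

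Let $x'$ be an independent copy of $x$, and put $v=F^*(x-x')$. By the Cauchy--Schwarz inequality in $y$,
$$ (\disc F)^2\le\E_{x,x'}|\E_y\exp(\ii\Re v^*y)|. $$
Apply Lemma \ref{lem:ld} to the coordinates of $v$, using \eqref{eq:R}, and to the projection of $x-x'$ on the $J$ eigenvectors just found. Outside an event of probability $e^{-3h_0}$,
$$ \max_b|v_b|\ll n^{1/10}|\theta|\sqrt L=o(\sqrt n),\qquad \|v\|^2\ge nJ. $$
By {\bf C0}, an off-diagonal entry satisfies $|\E\exp(\ii\Re\bar w\zeta)|\le e^{-c|w|^2}$ for small $w\in\F$, with a constant $c>0$. Hence $(\disc F)^2\le e^{-cJ}+e^{-3h_0}$.
\end{proof}

\subsection{Increasing the frequency}

Let $A_s$ be the leading $s\times s$ block of $A$, for $s_0:=\lceil N-n^{1/4}\rceil\le s\le N$. Let $\mathcal E_s$ be the typical event that $A_{s_0},\dots,A_s$ are all $L$-regular. Define
$$ b(s,\theta):=\sup_{x,y}\E\big[\one_{\mathcal E_s}\disc_{x,y}F_\theta(A_s)\big], $$
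where the supremum is over admissible laws.

\begin{lemma}\label{lem:step}
Let $\Theta\ge n^{1/4}$ and $h\le h_0$. Assume that $r:=\lfloor h/(4k\log\Theta)\rfloor\ge L^2$ and that $s+r\le N$. If $b(s,\theta)\le e^{-h}$ whenever $K\le|\theta|\le\Theta$, then
$$ b(s+r,\theta)\le e^{-h/(40k)}\qquad\text{whenever }\Theta\le|\theta|\le\Theta^{3/2}. $$
\end{lemma}

\begin{proof}
By continuity we may assume that no $\theta_l$ vanishes.

\emph{Step 1: Schur's formula modulo low rank.} Fix $A_s$ such that $\mathcal E_s$ holds, put $R_l=R_{A_s}(z_l)$, and write
$$ A_{s+r}=\begin{pmatrix}A_s&X\\X^*&B\end{pmatrix}. $$
Let $\Gamma$ be the event that $A_{s+r}$ is $L$-regular, that $\|X\|\le n$, and that $\|B-z_l-X^*R_lX\|\le K$ for all $l$. By \eqref{eq:R} and Lemma \ref{lem:ld}, the norm conditions fail with probability at most $e^{-3h_0}$.

Write $\equiv$ for equality up to a matrix of rank $O(L)$. Fix $l$, and let $\hat R_{11},\dots,\hat R_{22}$ be the blocks of $\hat R=R_{A_{s+r}}(z_l)$. On $\Gamma$ we have $(A_{s+r}-z_l)\hat R\equiv1$ and $R_l(A_s-z_l)\equiv1$. Multiplying out gives $\hat R_{12}\equiv-R_lX\hat R_{22}$, and then
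$$ \hat R_{11}\equiv R_l+R_lX\hat R_{22}X^*R_l,\qquad (B-z_l-X^*R_lX)\hat R_{22}\equiv1. $$
By the last relation, all but $O(L)$ eigenvalues of $\hat R_{22}$ have modulus at least $1/K$. Also $\|\hat R_{22}\|\ll rL$ by \eqref{eq:R}. So there is a Hermitian $Q_l$ over $\F$ with
\begin{equation}\label{eq:schur}
\hat R_{11}\equiv R_l+R_lXQ_lX^*R_l,\qquad \|Q_l\|,\|Q_l^{-1}\|\le K.
\end{equation}
The two sides differ in norm by at most a fixed power of $n$.

\emph{Step 2: resampling.} Let $(X',B')$ be an independent copy of $(X,B)$, with associated $\Gamma'$ and $Q_l'$. Put
$$ \mathbf X=(X,X'),\qquad \mathbf Q_l=\operatorname{diag}(Q_l,-Q_l'),\qquad H=\sum_l\theta_lR_l\mathbf X\mathbf Q_l\mathbf X^*R_l. $$
The term $R_l$ in \eqref{eq:schur} cancels between the two copies. Parts (a), (c) and (b) of Lemma \ref{lem:disc}, in this order, give
\begin{equation}\label{eq:resample}
\big(\E_{X,B}\one_\Gamma\disc F_\theta(A_{s+r})\big)^2\le\Theta^{O(L)}\,\E_{X,B,X',B'}\one_\Gamma\one_{\Gamma'}\disc H.
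\end{equation}
From here on, $x$ and $y$ are restricted to $\F^s$.

\emph{Step 3: the sieve.} Let $\xi_l(x)=\mathbf X^*R_lx\in\F^{2r}$, so that
$$ x^*Hy=\sum_l\xi_l(x)^*\,\theta_l\mathbf Q_l\xi_l(y). $$
The vectors $\xi_l(x)$ have $d=2rk\beta$ real coordinates in all. By Lemma \ref{lem:ld}, we may require $\|\xi_l(x)\|,\|\xi_l(y)\|\le K$ in the definition of $\disc H$, at an expected cost $O(e^{-3h_0})$. Apply Lemma \ref{lem:sieve}(b) with the bounds $K$ and $K^2|\theta_l|$ in block $l$. Put $\Lambda_l=\min(|\theta_l|,\Theta)$ and
$$ \pi_x:=\P_{x,x'}\big(\|\xi_l(x)-\xi_l(x')\|\le K/\Lambda_l\text{ for all }l\big), $$
and define $\pi_y$ in the same way. Since $\|\mathbf Q_l^{-1}\|\le K$ and $4r\le K^2$, the two probabilities in the sieve are at most $\pi_x$ and $\pi_y$. Apart from the cost just mentioned,
\begin{equation}\label{eq:sieve}
\disc H\le(CK^{3/2})^d\sqrt{\pi_x\pi_y}\prod_l(1+|\theta_l|)^{r\beta}.
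\end{equation}

\emph{Step 4: small ball probabilities.} By Lemma \ref{lem:sieve}(a),
$$ \pi_x\le C^d\,\E_\vartheta\Big|\E_x\exp\Big(\ii\Re\sum_lx^*R_l\mathbf X\vartheta_l\Big)\Big|, $$
where the real coordinates of $\vartheta_l\in\F^{2r}$ are uniform on $[-\Lambda_l/K,\Lambda_l/K]$. All of these coordinates have modulus at most $K$ with probability at most $\prod_l(2K^2/(1+\Lambda_l))^{2r\beta}$.

For any other $\vartheta$, there is a column index $a$ such that $\vartheta^a=(\vartheta_{la})_{l\le k}$ satisfies $K\le|\vartheta^a|\le\Theta$. The phase is then $\Re x^*(F_{\vartheta^a}(A_s)\mathbf Xe_a+v)$, where $v$ does not involve the column $\mathbf Xe_a$. This column is admissible, and it is independent of $A_s$ and of the other columns. Multiply by $\one_{\mathcal E_s}$ and average over $A_s$ and $\mathbf X$. By Lemma \ref{lem:disc}(d) and the hypothesis, the result is at most $2e^{-h}\le2\Theta^{-d}$. Consequently
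$$ \E\one_{\mathcal E_s}\pi_x\le(CK^2)^d\prod_l(1+\Lambda_l)^{-2r\beta}, $$
and the same holds for $\pi_y$.

By the Cauchy--Schwarz inequality, the right side of \eqref{eq:sieve} has expectation on $\mathcal E_s$ at most
$$ K^{4d}\prod_l\Big(\frac{1+|\theta_l|}{(1+\Lambda_l)^2}\Big)^{r\beta}\le K^{4d}\Theta^{-r\beta/2}\le\Theta^{-r/3}. $$
Indeed, every ratio is at most $1$, the ratio for the largest $|\theta_l|$ is at most $\Theta^{-1/2}$, and $K^{8k}\le n^{1/25}\le\Theta^{1/6}$. We insert this in \eqref{eq:resample}. Since $r\ge L^2$ and $e^{-h_0}\le\Theta^{-r}$, we obtain
$$ b(s+r,\theta)\le\Theta^{-r/7}\le e^{-h/(40k)}. \qedhere $$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fourier}]
For $0\le j\le j_*:=\lfloor\omega\log n/(4\log(60k))\rfloor$, define
$$ \log\Theta_j=\Big(\frac32\Big)^j\frac{\log n}4,\qquad h_j=\frac{h_0}{(40k)^j},\qquad s_{j+1}=s_j+\Big\lfloor\frac{h_j}{4k\log\Theta_j}\Big\rfloor. $$
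The increments of $s_j$ are $\gg n^{3\omega/4}/\log n$, so they exceed $L^2$. Their sum is at most $h_0$, so $s_{j_*}\le N$. By Lemmas \ref{lem:base} and \ref{lem:step} and induction on $j$,
$$ b(s,\theta)\le e^{-h_j}\qquad\text{for all }s_j\le s\le N\text{ and }K\le|\theta|\le\Theta_j. $$
Both $h_{j_*}$ and $\log\Theta_{j_*}$ exceed a positive power of $n$. Take $\mathcal E=\mathcal E_N$.
\end{proof}

\section{The local limit theorem}\label{sec:llt}

We now prove Theorem \ref{thm:llt}. Fix $\kappa=\alpha/(200k)$, and let $c_2$ be given by Proposition \ref{prop:fourier}. The letters $L,K,J$ take new values in this section. We put $L=n^\gamma$, where $\gamma$ is so small that every factor $L^{O(1)}$ below is at most $\min(n^{\kappa/2},n^{c_2/2})$.

Fix disjoint index sets $T_1,T_2$ of size $\ell=\lceil L^3\rceil$, and put $T=T_1\cup T_2$. Let $\Pi_1,\Pi_2,\Pi$ be the corresponding coordinate projections. Let $\mathcal O$ be the real Euclidean space of Hermitian matrices over $\F$ that are supported on $(T_1\times T_2)\cup(T_2\times T_1)$, with the norm $\|\cdot\|_\HS$.

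\subsection{A perturbation that translates the nearby eigenvalues}

The next lemma gives a direction in $\mathcal O$ along which all eigenvalues close to $z$ move at nearly the same speed. This spares us any estimate of gaps at very small scales.

\begin{lemma}\label{lem:shift}
There is $K=L^{O(1)}$ such that, for each $z\in\B_\eps$, the following holds typically. There is $S\in\mathcal O$ with $0<\|S\|_\HS\le Kn$ such that, for every Hermitian $E$ over $\F$ supported on $T\times T$ with $\|E\|\le K^{-2}$, and every unit eigenvector $u\in\F^n$ of $W+E$ with eigenvalue $\lambda$,
\begin{enumerate}[(a)]
\item if $|\lambda-z|\le2/n$, then $\|\Pi u\|^2\le K/n$;
\item if $|\lambda-z|\le K^{-2}/n$, then $|u^*Su-1|\le1/K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta=L/n$ and $U=(W-z-\ii\eta)^{-1}$. By Lemma \ref{lem:local}, typically $\|\Pi U\Pi\|\ll\ell$ and $\|U\Pi\|^2\ll\ell/\eta$. By the resolvent identity, the first bound also holds with $W+E$ in place of $W$. Taking imaginary parts gives $\|\Pi u\|^2\ll\ell L/n$, which proves (a).

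Next we show that $U_j:=(W-z-\ii\Pi_j)^{-1}$ typically exists and satisfies
\begin{equation}\label{eq:absorb}
\|U_j\|\le L^{O(1)}n,\qquad\|U_j\Pi\|\le L^{O(1)}\sqrt n,\qquad j=1,2.
\end{equation}
Write $W=\left(\begin{smallmatrix}A&X\\X^*&B\end{smallmatrix}\right)$, with $B$ indexed by $T_j$. Put $R=R_A(z)$. Let the columns of $V$ be the $O(L)$ eigenvectors of $A$ with eigenvalue within $1/n$ of $z$. By \eqref{eq:R} and Lemma \ref{lem:ld}, typically
$$ \|RX\|\le L^5\sqrt n,\qquad\|X^*RX\|\le L^5,\qquad\|B-z-\ii\|\le L^5, $$
and every entry of $nV^*XX^*V-\ell$ is $O(L^{1/4}\sqrt\ell)$. The last bound implies that $\|w\|\le\sqrt n\|X^*w\|$ on the range of $V$.

Suppose that $(W-z-\ii\Pi_j)(y',y'')=(v',v'')$, where $\|(y',y'')\|=1$ and $\|(v',v'')\|=t^2/n$ with $0\le t\le1$. The imaginary part of the quadratic form gives $\|y''\|\le t/\sqrt n$. With $w=VV^*y'$, the two block equations give
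$$ y'=w+R(v'-Xy''),\qquad X^*w=v''-(B-z-\ii)y''-X^*R(v'-Xy''). $$
Thus $\|y'-w\|\le2L^5t$ and $\|w\|\le4L^5t$, so $1\le7L^5t$. This proves the first bound in \eqref{eq:absorb}. The second follows from the identities
$$ U_j\Pi_jU_j^*=\frac{U_j-U_j^*}{2\ii},\qquad U_j=U+\ii U_j(\Pi_j-\eta)U. $$

The eigenvector equation can be written $u=U_j((\lambda-z)u-Eu-\ii\Pi_ju)$. Therefore, in the situation of (b),
$$ \|u+\ii U_j\Pi_ju\|\le L^{O(1)}(n|\lambda-z|+\|E\|),\qquad j=1,2. $$
Define $S\in\mathcal O$ by $y^*Sy=\Re\big[(U_1\Pi_1y)^*U_2\Pi_2y\big]$ for $y\in\F^n$. Then (b) and the upper bound on $S$ hold when $K$ is a sufficiently large power of $L$. If $S=0$, no eigenvalue satisfies the hypothesis of (b), and any unit vector of $\mathcal O$ will do.
\end{proof}

\subsection{Proof of Theorem \ref{thm:llt}}

Take $K$ from Lemma \ref{lem:shift}, enlarged if necessary, and put
$$ J=K^{10},\qquad r=K^{-3},\qquad\tau=e^{-L}. $$
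We choose $c<\min(\gamma,c_2)$, so that $n\tau\le\delta/K$; it will be decreased again at the end. Write
$$ W=\begin{pmatrix}A&X\\X^*&B\end{pmatrix},\qquad X=(X_1,X_2), $$
with $B$ indexed by $T$ and the columns of $X_j$ indexed by $T_j$. Put $R_l=R^J_A(z_l)$. Let the columns of $V_l$ be the eigenvectors of $A$ omitted from $R_l$.

Call $W$ \emph{good} if the conclusion of Lemma \ref{lem:shift} holds at every $z_l$, the columns of $X$ have norm at most $2$, and
\begin{equation}\label{eq:good}
\|R_lX\|^2\le Kn/J,\qquad\|X_1^*R_lX_2\|_\HS\le K/\sqrt J,\qquad l=1,\dots,k.
\end{equation}
By \eqref{eq:R} and Lemma \ref{lem:ld}, $W$ is typically good.

We condition on $(A,B)$ and write $\P_X$ for the remaining probability. We may assume that $A$ is $L$-regular and lies in the event of Proposition \ref{prop:fourier}. Call this typical event $\mathcal E'$.

\smallskip
\emph{Step 1: cells.} For $j=1,2$, consider the values of $X_j$ whose columns have norm at most $2$. Classify them by rounding all entries of
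$$ V_l^*X_j,\qquad X_j^*R_lX_j,\qquad l=1,\dots,k, $$
to a grid of mesh $\tau$. A \emph{cell} is a product of one class for $X_1$ and one for $X_2$. There are at most $\exp(L^{O(1)})$ cells.

Discard the cells that contain no good matrix. In each remaining cell $\mathcal C$, choose a good matrix $W^\circ$, with block $X^\circ$. Let $S_l$ be the matrix that Lemma \ref{lem:shift} gives for $W^\circ$ at $z_l$. For $Y\in\mathcal O$, put
$$ \nu_l(Y):=\lambda_{i_l}(W^\circ+Y)-z_l. $$
For $X\in\mathcal C$, let $\Delta_l\in\mathcal O$ be the matrix whose $T_1\times T_2$ block is
$$ (X_1^\circ)^*R_lX_2^\circ-X_1^*R_lX_2. $$
If $W$ is good, then $\|\Delta_l\|_\HS\le r/2$ by \eqref{eq:good}. We claim that in this case, for $|t|\le1/n$,
\begin{equation}\label{eq:compare}
\begin{aligned}
\lambda_{i_l}(W)-z_l\le t&\ \Longrightarrow\ \nu_l(\Delta_l)\le t+|t|/K+n\tau,\\
\lambda_{i_l}(W)-z_l\ge t&\ \Longrightarrow\ \nu_l(\Delta_l)\ge t-|t|/K-n\tau.
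\end{aligned}
\end{equation}

To see this, take the Schur complement of $W-z_l-t$ with respect to the eigenvectors of $A$ retained in $R_l$. It is
$$ \begin{pmatrix}V_l^*AV_l-z_l-t&V_l^*X\\X^*V_l&B-z_l-t-X^*R_l(1-tR_l)^{-1}X\end{pmatrix}. $$
By \eqref{eq:good}, omitting $(1-tR_l)^{-1}$ changes the last block by at most $2|t|Kn/J$ in norm. By the definition of the cell, the displayed matrix is therefore also the Schur complement of $W^\circ+\Delta_l+E+E'-z_l-t$, with the same eliminated block. Here $E$ is supported on $T\times T$, $\|E\|\le4|t|Kn/J$, and $\|E'\|\le n\tau$. The two full matrices thus have the same inertia. Removing $E'$ moves every eigenvalue by at most $n\tau$. Now remove $E$ linearly in unit time. By Lemma \ref{lem:shift}(a), an eigenvalue within $2/n$ of $z_l$ moves at speed at most $\|E\|K/n\le|t|/K$. This proves \eqref{eq:compare}.

\smallskip
\emph{Step 2: smoothness on a cell.} Let $Z=(Z_l)$ be an independent standard Gaussian vector in $\mathcal O^k$, and put $Y_l=\Delta_l+\tau Z_l$. Typically $\|Z\|\le n$. Let $f_{\mathcal C}\ge0$ be the density of $Y=(Y_l)$ on the event $X\in\mathcal C$; its total mass is $\P_X(\mathcal C)$. Put
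$$ e_{\mathcal C}:=\int_{\|\vartheta\|\ge n^{2\kappa}}\|\vartheta\|\,|\hat f_{\mathcal C}(\vartheta)|\,d\vartheta. $$
This does not depend on the choice of $W^\circ$. We claim that
\begin{equation}\label{eq:e}
\E\Big[\one_{\mathcal E'}\sum_{\mathcal C}e_{\mathcal C}\Big]\quad\text{is negligible.}
\end{equation}

The frequencies $\|\vartheta\|\ge\tau^{-2}$ are controlled by the Gaussian factor $e^{-\tau^2\|\vartheta\|^2/2}$. Let $n^{2\kappa}\le\|\vartheta\|\le\tau^{-2}$. Then there are $a\in T_1$ and $b\in T_2$ such that $\theta=(-2\overline{(\vartheta_l)_{ab}})_{l\le k}$ satisfies $n^\kappa\le|\theta|\le2\tau^{-2}$. Condition on all columns of $X$ other than $x_a$ and $x_b$. Since $\mathcal C$ is a product set,
$$ |\hat f_{\mathcal C}(\vartheta)|\le\disc_{x_a,x_b}\Big(\sum_l\theta_lR_l\Big)\le\exp(L^{O(1)})\disc_{x_a,x_b}F_\theta(A). $$
The second inequality is Lemma \ref{lem:disc}(b), as the two matrices differ by rank $O(J)$. The number of cells and the volume of the frequency region are both at most $\exp(L^{O(1)})$. So \eqref{eq:e} follows from Proposition \ref{prop:fourier}.

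Put $s_l=\|S_l\|_\HS$, and use the orthogonal coordinates $Y_l=Y_l^\perp+t_lS_l/s_l$. Fix a Schwartz function on $\R^k$ whose Fourier transform equals $1$ on the unit ball, and rescale it to the frequency $n^{2\kappa}$. Split $f_{\mathcal C}$ into its convolution with this function in the variables $t=(t_l)$, and a remainder. The Fourier transform of the remainder vanishes for $\|\vartheta\|\le n^{2\kappa}$. Hence
\begin{equation}\label{eq:grad}
\|\nabla_tf_{\mathcal C}(Y^\perp,t)\|\ll n^{2\kappa(k+1)}\int_{\R^k}f_{\mathcal C}(Y^\perp,t')\,dt'+e_{\mathcal C}.
\end{equation}

\smallskip
\emph{Step 3: thin slabs.} Fix $Y_l^\perp$ with $\|Y_l^\perp\|_\HS\le r$, and regard $\nu_l$ as a function of $t_l\in[-3r,3r]$. It is Lipschitz. By first order perturbation theory and Lemma \ref{lem:shift}(b), its derivative is $(1+O(1/K))/s_l$ at almost every point where $|\nu_l|\le K^{-2}/n$. In particular it has at most one zero. Call $Y_l^\perp$ \emph{crossing} if there is a zero $t_l^*$ with $|t_l^*|\le2r$. For $\delta'\le2\delta_0$, let
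$$ \Omega(\delta'):=\{Y:\ Y_l^\perp\text{ is crossing},\ |t_l|\le3r,\ |\nu_l(Y_l)|\le\delta'\text{ for all }l\}. $$
We have $\delta_0=o(K^{-2}/n)$ and $\delta_0s_l=o(r)$. This has two consequences. First, over each $Y^\perp$ whose components are all crossing, $\Omega(\delta')$ is a box in $t$ whose $l$th side has endpoints
\begin{equation}\label{eq:box}
t_l^*\pm(1+O(1/K))\,\delta's_l.
\end{equation}
Second, a point with all $\|Y_l\|_\HS\le r$ lies in $\Omega(\delta')$ exactly when all $|\nu_l(Y_l)|\le\delta'$. So if $W$ is good and $\|Z\|\le n$, then \eqref{eq:compare} gives
\begin{equation}\label{eq:sandwich}
Y\in\Omega(\delta_-)\ \Longrightarrow\ \max_l|\lambda_{i_l}(W)-z_l|\le\delta\ \Longrightarrow\ Y\in\Omega(\delta_+),
\end{equation}
where $\delta_\pm=(1\pm4/K)\delta$.

The box \eqref{eq:box} has volume $O((\delta'Kn)^k)$ and diameter $O(Kn^{-\alpha})$. On this box, replace $f_{\mathcal C}$ by its value at $t^*$ and use \eqref{eq:grad}. Then integrate over $Y^\perp$, which ranges over a set of volume at most $1$. Since $(Kn^{2\kappa})^{k+1}\le n^{\alpha/2}$, we obtain
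\begin{equation}\label{eq:slab}
\frac1{(2\delta')^k}\int_{\Omega(\delta')}f_{\mathcal C}=(1+O(1/K))\,\Xi_{\mathcal C}+O\big(n^{k-\alpha/2}(\P_X(\mathcal C)+e_{\mathcal C})\big).
\end{equation}
Here
$$ \Xi_{\mathcal C}:=s_1\cdots s_k\int_{\text{crossing}}f_{\mathcal C}(Y^\perp,t^*)\,dY^\perp $$
is nonnegative and does not depend on $\delta'$.

\smallskip
\emph{Step 4: summing over cells.} We need \eqref{eq:slab} only for cells in which $\Omega(\delta_0)$ is nonempty. In such a cell each $\nu_l$ vanishes at a point of norm at most $3r$. For a good $W$ in the cell, Lemma \ref{lem:shift}(a) then gives $|\nu_l(\Delta_l)|\le4rK/n$, and \eqref{eq:compare} gives $|\lambda_{i_l}(W)-z_l|\le1/n$. These cells therefore have total probability at most
$$ \P_X\big(\max_l|\lambda_{i_l}(W)-z_l|\le1/n\big)+\P_X(W\text{ is not good}). $$
Sum \eqref{eq:slab} over them, and use \eqref{eq:sandwich} for both $\delta$ and $\delta_0$. Eliminate $\sum_{\mathcal C}\Xi_{\mathcal C}$ between the two estimates, and average over $(A,B)$ using \eqref{eq:e}. The result is
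$$ |p^I_\delta(z)-p^I_{\delta_0}(z)|\ll K^{-1}p^I_{\delta_0}(z)+n^{-\alpha/2}p^I_{1/n}(z)+\delta^{-k}\exp(-n^{c_3}), $$
where $c_3>0$ does not depend on $c$. Taking $c$ small proves \eqref{eq:llt}.

\smallskip
\emph{Step 5: unlabelled eigenvalues.} The cells, the matrices $S_l$ and the densities $f_{\mathcal C}$ do not depend on $I$. So we may take the union over $I$ in \eqref{eq:sandwich}. Fix $Y^\perp$. On the $l$th axis, consider the zeros $t_l^*$ obtained from all choices of $i_l$. Contract each point towards the nearest such zero by the factor $\varrho=(1-C/K)\delta/\delta_0$, where $C$ is a large constant.

The product of these maps is injective and multiplies volume by $\varrho^k$. By \eqref{eq:box}, it sends $\bigcup_I\Omega((\delta_0)_+)$ into $\bigcup_I\Omega(\delta_-)$, and it moves the points of the former set by $O(Kn^{-\alpha})$. By \eqref{eq:grad}, the error caused by this displacement is bounded by the sum over $I$ of the additive errors in Step 4. Thus
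$$ q_\delta(z)\ge(1-O(1/K))q_{\delta_0}(z)-O\Big(n^{-\alpha/2}\sum_Ip^I_{1/n}(z)+n^k\delta^{-k}\exp(-n^{c_3})\Big). $$
By \eqref{eq:regular}, $\sum_Ip^I_{1/n}(z)\ll(nL)^k$. This proves \eqref{eq:llt2}. \qed

\section{The Four Moment Theorem}\label{sec:4moment}

It remains to compare ensembles at the coarse scale $\delta_0$. Theorem \ref{thm:OV} does not cover a general source, so we give the argument. It is the exchange method of \cite{TVuniv}, applied to regularized eigenvalues as in \cite{LLM}.

\begin{proposition}\label{prop:coarse}
Let $\alpha=1/40$. In the setting of Theorem \ref{thm:main}, if $|G|\le1$ and $G$ has Lipschitz constant $O(n^{1+\alpha})$, then the two expectations differ by $O(n^{-\alpha})$.
\end{proposition}

\begin{proof}
Put $\eta=n^{-1-2\alpha}$ and $L=n^\alpha$. Mollifying $G$ at scale $\eta$ costs $O(n^{-\alpha})$, so we may assume that $|\nabla^jG|\ll\eta^{-j}$ for $j\le5$. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For Hermitian $H$, define
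$$ \mathcal N(x)=\tr\chi\Big(\frac{x-H}\eta\Big),\qquad\tilde\lambda_i(H)=\int_\R\big(\one_{x>0}-\chi(\mathcal N(x)-i+1)\big)\,dx. $$
Then $\lambda_i\le\tilde\lambda_i\le\lambda_i+\eta$. So replacing $\lambda_i$ by $\tilde\lambda_i$ also costs $O(n^{-\alpha})$. Only the points $x\in[\lambda_i,\lambda_i+\eta]$ contribute to the derivatives of $\tilde\lambda_i$.

Exchange the entries of $W_n$ for those of $W_n'$ one at a time. Each intermediate Wigner matrix satisfies {\bf C0}. Let $H$ be obtained from an intermediate matrix by changing one entry, and its conjugate, by at most $n^{-1/4}$. By Lemma \ref{lem:local} and the resolvent identity, the following holds typically for all such $H$. The eigenvalues $\lambda_{i_l}(H)$ lie within $o(1)$ of $\B_\eps$, and the entries of $(H-x-\ii L/n)^{-1}$ are $O(1)$ for $x\in\B_{\eps/2}$.

The function $y\mapsto y\Im(H-x-\ii y)^{-1}_{aa}$ is increasing. Hence, for $0<y\le L/n$, each entry of $(H-x-\ii y)^{-1}$ has $y$-derivative $O(L/(ny^2))$, and so is $O(L/(ny))$.

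The derivative of $\mathcal N(x)$ in the direction $E$ is $\tr Ef(H)$, where $f(\lambda)=-\eta^{-1}\chi'((x-\lambda)/\eta)$. This $f$ has an almost analytic extension, supported in a box of side $O(\eta)$, with $|\bar\partial f(w)|\ll\eta^{-7}|\Im w|^5$. Let $\partial^j$ be any derivative of order $1\le j\le5$ in the real coordinates of one entry. The Helffer--Sj\"ostrand formula gives $|\partial^j\mathcal N(x)|\ll(L/(n\eta))^j=n^{3\alpha j}$ for the relevant $x$. Consequently
$$ |\partial^j\tilde\lambda_{i_l}|\ll\eta\,n^{3\alpha j},\qquad|\partial^jG(\tilde\lambda_{i_1},\dots,\tilde\lambda_{i_k})|\ll n^{3\alpha j}. $$
For arbitrary $H$ the same formula gives polynomial bounds, which suffice off the typical event.

At each exchange, expand around the matrix in which the entry $\zeta_{ij}$ is set to zero. Expand to order $4$ if $i\ne j$, and to order $2$ if $i=j$. The Taylor polynomials have equal expectations. The remainders add up to $O(n^{2-5/2+15\alpha}+n^{1-3/2+9\alpha})=O(n^{-1/8})$.
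\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:llt} with $\alpha=1/40$ and with $\eps/2$ in place of $\eps$. Call the resulting constant $c'$; we may assume $c'\le\alpha$. Put $\delta=\exp(-n^{c'})$ and $c=c'/3$.

The function $p^I_\delta$ is the probability density of $(\lambda_{i_l}(W_n))_l$ plus independent noise uniform on $[-\delta,\delta]^k$. The Lipschitz bound therefore gives
$$ \E G(\lambda_{i_1}(W_n),\dots,\lambda_{i_k}(W_n))=\int Gp^I_\delta+O(\delta\exp(n^c)). $$
By Lemmas \ref{lem:local} and \ref{lem:gap}, the points $z$ not covered by Theorem \ref{thm:llt} have mass $O(n^{-c'/2})$ under both $p^I_\delta$ and $p^I_{\delta_0}$. Integrating \eqref{eq:llt} over the remaining bounded set gives
$$ \int|p^I_\delta-p^I_{\delta_0}|\ll n^{-c'/2}. $$
So, at a cost $O(n^{-c'/2})$, we may replace $G$ by its average over cubes of side $2\delta_0$. The same holds for $W_n'$. The averaged function has Lipschitz constant $O(1/\delta_0)=O(n^{1+\alpha})$, and Proposition \ref{prop:coarse} applies to it.
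\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sine}]
Write $\rho=\rho_n(x_n)$. We use bulk universality with a polynomial rate \cite[Corollary 2.6]{EKS}, which builds on \cite{LSY}. For each $j$ there is $b_j>0$ such that, for every $\Phi\in C_c^\infty(\R^j)$,
\begin{equation}\label{eq:EKS}
\E\sum_{i_1,\dots,i_j\text{ distinct}}\Phi\big(n\rho(\lambda_{i_1}-x_n),\dots,n\rho(\lambda_{i_j}-x_n)\big)=\int\Phi\Upsilon_j+O_\Phi(n^{-b_j}).
\end{equation}
That result applies because $\|\E W_n\|$ is bounded, $\rho\ge\eps$, and the entries of $M_n$ are independent with bounded moments and uniformly nondegenerate covariance.

Restrict to $j\in\{k,k+1\}$ and to $\Phi$ supported in a fixed compact set. By the Banach--Steinhaus theorem, the error in \eqref{eq:EKS} is $O(n^{-b_j}\|\Phi\|_{C^s})$ for some finite $s$. Choose $\alpha>0$ so small that $(2s+k+2)\alpha<\min(b_k,b_{k+1},1)$, and put $\delta_0=n^{-1-\alpha}$.

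Let $N_l$ be the number of eigenvalues in $[z_l-\delta,z_l+\delta]$. Suppose first that $\delta_0\le\delta=o(1/n)$. In \eqref{eq:EKS}, approximate indicator functions from above and below at the scale $n^{-2\alpha}$. The functions $\Upsilon_j$ are continuous, so
\begin{gather*}
\E\prod_lN_l=(\Upsilon_k(u)+o(1))(2n\rho\delta)^k,\\
\E\Big[\sum_j(N_j-1)\prod_lN_l\Big]=o((n\delta)^k).
\end{gather*}
The theorem follows in this range, because
$$ \Big(1-\sum_j(N_j-1)\Big)\prod_lN_l\le\one_{\{\min_lN_l\ge1\}}\le\prod_lN_l. $$
In particular, $q_{\delta_0}(z)$ and $\sum_Ip^I_{\delta_0}(z)$ both equal $(\Upsilon_k(u)+o(1))(n\rho)^k$.

Now let $\exp(-n^c)\le\delta\le\delta_0$, with $c$ from Theorem \ref{thm:llt}. The lower bound on $q_\delta(z)$ follows from \eqref{eq:llt2}. For the upper bound, use $q_\delta\le\sum_Ip^I_\delta$ and sum \eqref{eq:llt} over $I$. By \eqref{eq:regular}, $\sum_Ip^I_{1/n}(z)\ll n^{k+c/2}$, so the total error is $o(n^k)$.
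\end{proof}

\end{document}
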